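# A short proof of eventual categoricity from large cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shelah and Vasey proved the eventual categoricity conjecture for abstract elementary classes (AECs) from strongly compact cardinals. We give a short proof with the same thresholds. It follows Morley's argument: an omitted type remains omitted in an atomic model over a long Morley sequence. It uses no good frames, weak diamond, excellence or earlier categoricity transfer. It also shows that a proper class of measurable cardinals implies the conjecture.

## 1. Introduction

Put $h(\theta)=\beth_{(2^\theta)^+}$. Let $\kappa$ be strongly compact or $\aleph_0$. Following [SV], an AEC $(K,\le)$ is *$\kappa$-compact* if $\kappa\le \mathrm{LS}(K)$, it has no models of size below $\mathrm{LS}(K)$, and it is closed under $\kappa$-complete ultraproducts. The last condition includes that these ultraproducts preserve $\le$ and that the diagonal maps $M\to M^U$ are $K$-embeddings.

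We prove the main theorem of [SV] in its general form.

**Theorem A** ([SV, Theorem 14.5]). *Let $K$ be a $\kappa$-compact AEC that is categorical in some $\mu>\mathrm{LS}(K)$. Then there is $\chi<h(\mathrm{LS}(K))$ such that $K$ is categorical in every cardinal $\ge\min(\mu,\chi)$.*

**Corollary B** ([SV, Corollary 14.7]). *Let $\kappa$ be strongly compact.*

1. *An AEC with $\mathrm{LS}(K)<\kappa$ that is categorical in some cardinal $\ge h(\kappa)$ is categorical in all of them.*
2. *The same holds for an $L_{\kappa,\omega}$-theory $T$ in a vocabulary $\tau$, with threshold $h(|T|+|\tau|+\kappa)$.*

### Earlier results

Makkai and Shelah [MS] proved the transfer for $L_{\kappa,\omega}$ when the categoricity cardinal is a successor. Boney [Bo] extended this to AECs, using work of Grossberg and VanDieren [GV]. Vasey [V3] removed the successor hypothesis for tame AECs with amalgamation and prime models.

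Shelah and Vasey obtain the required prime models from excellence. Their proof uses the good frames and orthogonality calculus of [S3], an axiomatic theory of multidimensional independence, and a weak diamond argument in each dimension. It ends by applying earlier categoricity transfers. Leung [L] follows the same route for short AECs with amalgamation over sets.

Assuming $2^\rho<2^{\rho^+}$ for all $\rho$, Shelah and Vasey also prove the conjecture from measurable cardinals, and for AECs with amalgamation. The amalgamation result is a separate theorem, which we do not treat. A preprint of Espíndola [E] announces a topos-theoretic proof of the conjecture in ZFC. It gives no explicit threshold, so it does not yield Theorem A or Corollary B, and we do not use it.

### What is new

We deduce Theorem A from the following ZFC theorem. The terminology is recalled in §2.

**Theorem C.** *Let $K$ be an AEC with amalgamation, joint embedding, no maximal models, and no models of size below $\theta=\mathrm{LS}(K)$. Let $\lambda>\theta$ be regular. Assume:*

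- **(H1)** *There is a nonprincipal ultrafilter $U$ on a cardinal $\le\theta$ such that $M\le N$ implies $M\le M^U\le N^U$.*
- **(H2)** *For every $\rho$, all sufficiently large models are $\rho$-saturated.*
- **(H3)** *A map on a set of size $\lambda$ is elementary if its restrictions to all subsets of size $<\lambda$ are elementary.*

*Then every $\lambda$-saturated model is saturated.*

Theorem C also removes the cardinal arithmetic from the measurable case, at the price of an explicit threshold. To my knowledge this is new, apart from the announcement [E].

**Theorem D.** *Assume there is a proper class of measurable cardinals. For every $\theta_0$ there is $\mu_0$ such that an AEC with $\mathrm{LS}(K)\le\theta_0$ that is categorical in some cardinal $\ge\mu_0$ is categorical in all of them.*

The main new step is Proposition 3. It builds a model that is atomic over a given set along a whole club of a filtration, including at points of small cofinality. This is what allows the proposition to be applied again to finite unions of the models it produces. The resulting models are indexed by finite sets, but we need no independence relation on such diagrams.

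Several ideas are borrowed. The overall plan is Morley's [Mo]. Obtaining free extensions of types from ultrapowers goes back to [MS, KS]. Obtaining isolation by spoiling it for as long as possible is the method of reduced and dominated extensions, as in [MS], [V4] and [SV, §12]. Indexing models by finite sets comes from [S1]. The device in Lemma 4 of moving some coordinates into the base is familiar from [S2, Chapter XII] and [BHHKK].

### Quoted results

Besides Łoś's theorem for AECs [Bo, Theorem 4.3] and the standard facts in §2, we quote two published theorems. Both are also inputs to [SV], and neither transfers categoricity. We use them only in §7, to check the hypotheses of Theorem C.

**Fact I** (Kolman–Shelah [KS]). *Let $\kappa$ be measurable and let $K$ be an AEC closed under $\kappa$-complete ultraproducts. If $K$ is categorical in $\mu>\mathrm{LS}(K)+\kappa$, then its models of size in $[\mathrm{LS}(K)+\kappa,\mu)$ have amalgamation.*

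**Fact II** (Vasey [V1, Theorem 0.1]). *If an AEC with amalgamation and no maximal models is categorical in $\mu>\mathrm{LS}(K)$, then its model of size $\mu$ is saturated.*

## 2. Conventions

Given amalgamation, joint embedding and no maximal models, we work as usual in a class-sized monster model $\mathfrak C$. A *model* is a set-sized $M\le\mathfrak C$. Sets are treated as tuples, and "fixes" means "fixes pointwise". Types are orbits: $x\equiv_A y$ means that an automorphism fixing $A$ sends $x$ to $y$. A partial map is *elementary* if it extends to an automorphism. Every $K$-embedding between models is elementary.

For $\rho>\theta=\mathrm{LS}(K)$, a model $N$ is *$\rho$-saturated* if it realizes all $1$-types over its subsets of size $<\rho$. It is *saturated* if it is $|N|$-saturated. We use three standard facts; see [Ba] for the first two and [V2, 9.2] for the third.

- If $N$ is $\rho$-saturated and $|Y|<\rho$, every elementary map from a subset of $Y$ into $N$ extends to an elementary map $Y\to N$. Saturated models of the same size are isomorphic.
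- By Shelah's presentation theorem, models have expansions by $\theta$ functions in which every substructure is a $K$-submodel. Morley's method then gives Ehrenfeucht–Mostowski models $\mathrm{EM}(I)$ in a vocabulary of size $\theta$.
- (Morley's omitting types theorem.) If all models of some size $\mu>\theta$ are $\theta^+$-saturated, then for some $\chi<h(\theta)$ all models of size $\ge\chi$ are $\theta^+$-saturated.

A *global type* $r$ is a coherent choice of a type $r|Z$ over every set $Z$. It is *$A$-invariant* if it is preserved by all automorphisms fixing $A$. A global $1$-type $q$ is *nonalgebraic* if $q|Z$ is never realized in $Z$.

Write $X\perp_Z Y$ (*weak orthogonality*) if $X'\equiv_Z X$ and $Y'\equiv_Z Y$ imply $X'Y'\equiv_Z XY$. Equivalently, $(\sigma|X)\cup\mathrm{id}_{YZ}$ is elementary for every automorphism $\sigma$ fixing $Z$. This relation is symmetric in $X$ and $Y$, passes to their subsets, and depends only on $\mathrm{tp}(X/Z)$ and $\mathrm{tp}(Y/Z)$.

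**In §§3–6 we assume the hypotheses of Theorem C.** *Small* means of size $<\lambda$. For a set $A$ of size $\lambda$, we write $(A^i)_{i<\lambda}$ for a *filtration*: a continuous increasing chain of small sets with union $A$. Models are filtered by submodels. Any two filtrations agree on a club.

## 3. Stability and invariant types

The arguments in this section are standard.

**Lemma 1.**

(a) *Over a set of size $\chi\ge\theta$ there are at most $\chi$ types of finite tuples, and at most $\chi^\rho$ types of tuples of infinite length $\rho$.*

(b) *For each $\rho$ there is a bound on the length of sequences $(z_\alpha)$ of $\rho$-tuples such that $z_\alpha z_\beta\not\equiv z_\beta z_\alpha$ for all $\alpha<\beta$.*

(c) *Let $|M|=\lambda$. For club many $\delta$, finite tuples with the same type over every $M^i$, $i<\delta$, have the same type over $M^\delta$.*

*Proof.* By (H2), the union of the models $\mathrm{EM}(\nu)$, for $\nu$ an ordinal, realizes all types over its subsets. So we may take this union to be $\mathfrak C$.

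Write a tuple as a sequence of terms in a list $(j_\xi)$ of ordinals. Its *pattern* over a set $X$ of ordinals records:

- the terms, and the order relations among the $j_\xi$;
- for each $\xi$, the least element of $X$ that is $\ge j_\xi$, if there is one, and whether it equals $j_\xi$.

Order isomorphisms induce isomorphisms of EM models. Hence tuples with the same pattern over $X$ have the same type over $\mathrm{EM}(X)$. Counting patterns gives (a).

(b) We may assume $\rho$ is infinite. In a long enough sequence, the Erdős–Rado theorem gives three members whose three increasing pairs have the same pattern over $\emptyset$. For any linear order $I$, this pattern defines a total preorder on $I\times\rho$. Transitivity holds because it involves only three indices from $I$. The EM model over the quotient order contains tuples $z'_l$, $l\in I$, all of whose increasing pairs have the type of those three pairs.

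Take $\chi=\chi^\rho\ge\theta$. Choose $I$ of size $>\chi$ with a subset $I_0$ of size $\chi$ that meets every interval $(l,l')$. If $l<m<l'$, then $z'_lz'_m\not\equiv z'_{l'}z'_m$. So the $z'_l$ have distinct types over $\bigcup_{m\in I_0}z'_m$, contradicting (a).

(c) Choose a continuous increasing chain of small sets $X_i$ of ordinals with $M^i\subseteq\mathrm{EM}(X_i)$. Suppose there is a counterexample $c_\delta,c'_\delta$ for stationarily many limit $\delta$. The pattern of $c_\delta c'_\delta$ over $X_\delta$ mentions finitely many elements of $X_\delta$, all lying in some $X_i$ with $i<\delta$. By Fodor's lemma and counting, this pattern is the same for two of these ordinals $\delta<\gamma$.

Then $c_\gamma c'_\gamma$ also has this pattern over $X_\delta$. So $c_\delta c'_\delta\equiv_{M^\delta}c_\gamma c'_\gamma$. But $c_\gamma\equiv_{M^\delta}c'_\gamma$ and $c_\delta\not\equiv_{M^\delta}c'_\delta$, a contradiction. ∎

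Let $F(M)$ be the result of iterating the $U$-ultrapower $\alpha$ times, taking unions at limits. Each step is a proper extension, so $|F(M)|\ge|\alpha|$. By (H2), we can therefore choose $\alpha$ so that all $F(M)$ are as saturated as we wish. We regard $F(M)$ as embedded in $\mathfrak C$ over $M$.

The functor $F$ also acts on subsets, giving $Z\subseteq F(Z)\subseteq F(M)$ for $Z\subseteq M$. Induction on $\alpha$ shows:

- every element of $F(M)$ lies in $F(Z)$ for some $Z\subseteq M$ of size $\le\theta$;
- if $M\le N$, then $F(M)\cap N=M$ inside $F(N)$;
- if an automorphism $f$ of $M$ fixes $Z$, then $F(f)$ extends $f$ and fixes $F(Z)$.

Consequently:

$$\text{If } Z\subseteq M \text{ and } y\subseteq F(Z),\text{ then } \mathrm{tp}(y/M)\text{ has a global } Z\text{-invariant extension.}\tag{$*$}$$

Indeed, over each $N\ge M$ take the type of $y$ computed in $F(N)$. These types are coherent. If $\sigma$ fixes $Z$, then cofinally many $N$ satisfy $\sigma(N)=N$. For these $N$, the map $F(\sigma|N)$ extends $\sigma|N$ and fixes $y$, which proves invariance.

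**Lemma 2.**

(a) *(Symmetry.) Let $r,r'$ be global $A$-invariant types. If $x\models r|A$ and $y\models r'|Ax$, then $x\models r|Ay$.*

(b) *Every type $\mathrm{tp}(x/M)$ over a model has exactly one global $M$-invariant extension. If $x$ is finite, the extension is invariant over a submodel of $M$ of size $\theta$. If $x$ is an element outside $M$, the extension is nonalgebraic.*

(c) *Distinct $1$-types over a model differ on a submodel of size $\theta$.*

(d) *Let $B$ and $N$ be models of size $\lambda$. For club many $\delta$, the type $\mathrm{tp}(N^\delta/B)$ has a global $B^\delta$-invariant extension.*

*Proof.* (a) Suppose not. Choose an arbitrarily long sequence with $x_\alpha\models r|Ax_{<\alpha}y_{<\alpha}$ and $y_\alpha\models r'|Ax_{\le\alpha}y_{<\alpha}$. For $\alpha<\beta$, invariance gives $x_\alpha y_\beta\equiv_A xy$ and $x_\beta y_\alpha\not\equiv_A xy$. The tuples $z_\alpha=Ax_\alpha y_\alpha$ contradict Lemma 1(b).

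(b) Realize the type in a sufficiently saturated $F(M)$. Existence follows from $(*)$, and the last two assertions follow from the first two properties of $F$.

For uniqueness, let $r_1,r_2$ be two $M$-invariant extensions. Let $y$ be any tuple, and let $r'$ be a global $M$-invariant extension of $\mathrm{tp}(y/M)$. Take $x_k\models r_k|My$ for $k=1,2$. By (a), $y\models r'|Mx_k$. Since $x_1\equiv_M x_2$ and $r'$ is invariant, $x_1y\equiv_M x_2y$.

(c) The two global extensions given by (b) are invariant over a common submodel of size $\theta$. If they agree on it, they are equal by uniqueness.

(d) Take $F(B)$ to be $\lambda^+$-saturated. After applying an automorphism fixing $B$, we may assume $N\subseteq F(B)=\bigcup_{i<\lambda}F(B^i)$. Then $N^\delta\subseteq F(B^\delta)$ for club many $\delta$. Apply $(*)$. ∎

## 4. Atomic models

Let $A\subseteq N$ both have size $\lambda$. Say that $N$ is *atomic over $A$* if, for club many $\delta$,

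$$N^\delta\perp_{A^\delta}Y\quad\text{for every small }Y\subseteq A.$$

**Proposition 3.** *Let $|A|=\lambda$. Suppose that for club many $\delta$:*

(i) *for every small $Y\subseteq A$, the type $\mathrm{tp}(Y/A^\delta)$ has a global $A^\delta$-invariant extension;*

(ii) *every map on $A^\delta$ that is elementary on each $A^i$, $i<\delta$, is elementary.*

*Then some saturated model of size $\lambda$ contains $A$ and is atomic over $A$.*

*Proof.* Pass to a club, so that (i) holds for all $\delta<\lambda$ and (ii) holds for all limit $\delta<\lambda$. By (H3), (ii) also holds for $A^\lambda=A$. These properties survive passing to a smaller club.

*A construction.* We build models $N_i\supseteq A^i$ for $i\le\lambda$, small for $i<\lambda$. With them we build a continuous directed system of $K$-embeddings $f_{ij}:N_i\to N_j$ fixing $A^i$.

At step $i$ we are free to choose an automorphism $\sigma_i$ fixing $A^i$. Put $f_{i,i+1}=\sigma_i|N_i$. Let $N_{i+1}$ contain $\sigma_i(N_i)\cup A^{i+1}$ and realize all $1$-types over $\sigma_i(N_i)$. It can be taken small by Lemma 1(a).

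At a limit $\delta\le\lambda$, embed the direct limit in $\mathfrak C$. The induced map on $A^\delta$ is elementary by (ii). After composing with an automorphism, it is the identity.

The result $N=N_\lambda$ is a saturated model of size $\lambda$ containing $A$. It has the filtration $N^i=f_{i\lambda}(N_i)$, and $N^i\equiv_{A^{i+1}}\sigma_i(N_i)$. We run this construction twice.

*First run.* Call step $i$ *bad* if $N_i\not\perp_{A^i}A^\gamma$ for some $\gamma$ with $i<\gamma<\lambda$. In that case delete the terms of the filtration strictly between $i$ and $\gamma$, and reindex so that $\gamma=i+1$. By regularity of $\lambda$, the terms retained during the whole run form a club.

At every step, fix a global $A^i$-invariant extension $r_i$ of $\mathrm{tp}(A^{i+1}/A^i)$. If $i$ is not bad, take $\sigma_i=\mathrm{id}$. If $i$ is bad, two conjugates of $A^{i+1}$ over $A^i$ have different types over $N_i$. One of them, say $Y$, does not realize $r_i|N_i$. Choose $\sigma_i$ sending $Y$ to $A^{i+1}$. By invariance of $r_i$, the resulting model $N$ satisfies

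$$A^{i+1}\not\models r_i|N^i\quad\text{for every bad } i.\tag{1}$$

*Second run.* Use the retained filtration and the same types $r_i$, and call the models $B_i$. This time always take $Y\models r_i|B_i$, and choose $\sigma_i$ sending $Y$ to $A^{i+1}$. The resulting model $B\supseteq A$ satisfies

$$A^{i+1}\models r_i|B^i\quad\text{for every } i.\tag{2}$$

*Comparison.* By Lemma 2(d), for club many $\delta$ the type $\mathrm{tp}(N^\delta/B)$ has a global $B^\delta$-invariant extension $r'$. In particular $N^\delta\models r'|B^\delta A^{\delta+1}$. The type $r_\delta$ is also $B^\delta$-invariant, since $A^\delta\subseteq B^\delta$. So (2) and symmetry give

$$A^{\delta+1}\models r_\delta|B^\delta N^\delta.$$

By (1), $\delta$ is not bad. Since $N^\delta\equiv_{A^\delta}N_\delta$, this shows that $N$ is atomic over $A$. ∎

## 5. A model over a long Morley sequence

Fix a saturated model $M$ of size $\lambda$, a filtration $(M^i)$, and a global $M^0$-invariant $1$-type $q$. Let $J$ be an ordinal. Let $(a_j)_{j\in J}$ be a *Morley sequence* in $q$ over $M$, meaning that $a_j\models q|Ma_{<j}$. For finite $u\subseteq J$, write $a_u=(a_j)_{j\in u}$.

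By invariance, Morley sequences of length $n$ over a set $Z\supseteq M^0$ all have the same type over $Z$. These types form a global $M^0$-invariant type $q^{(n)}$. By symmetry, applied to adjacent transpositions, every permutation of a finite Morley sequence is a Morley sequence.

Let $\mathcal T$ be a nonempty family of finite subsets of $J$ that is closed under subsets. A *system on $\mathcal T$* is a family $(D_u)_{u\in\mathcal T}$ of saturated models of size $\lambda$ such that $D_\emptyset=M$ and, for $u\ne\emptyset$, the model $D_u$ contains and is atomic over

$$\partial_u=a_u\cup\bigcup_{v\subsetneq u}D_v .$$

Fix filtrations of the $D_u$, and filter $\partial_u$ by $\partial_u^\delta=a_u\cup\bigcup_{v\subsetneq u}D_v^\delta$.

In the next two lemmas, $w\subseteq J$ is finite and we have a system on some $\mathcal T\subseteq\mathcal P(w)$. Call $\delta$ *good* if, for every nonempty $u\in\mathcal T$,

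$$\partial_u^\delta\subseteq D_u^\delta\qquad\text{and}\qquad D_u^\delta\perp_{\partial_u^\delta}Y\ \text{ for all small }Y\subseteq\partial_u.$$

The good ordinals contain a club.

**Lemma 4 (Gluing).** *Let $\delta$ be good. Let $g$ be an elementary map on $M^\delta a_w$. For $u\in\mathcal T$, let $g_u$ be an elementary map on $D_u^\delta$ that extends $g|M^\delta a_u$ and all $g_v$ with $v\subseteq u$. Then a single automorphism extends $g$ and all the $g_u$.*

*Proof.* Induct on $|\mathcal T|$. The case $\mathcal T=\{\emptyset\}$ is trivial. Otherwise let $t\in\mathcal T$ be maximal, and put

$$\mathcal T'=\mathcal T\setminus\{t\},\qquad R=a_w\cup\bigcup_{u\in\mathcal T'}D_u^\delta .$$

By induction we may assume that $g$ and all $g_u$ with $u\in\mathcal T'$ are identity maps. Then $g_t$ fixes $\partial_t^\delta$, so it suffices to show $D_t^\delta\perp_{\partial_t^\delta}R$. Since $\delta$ is good, it is enough to find an automorphism that fixes $\partial_t^\delta$ and maps $R$ into $\partial_t$.

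Let $f$ fix $M^\delta a_t$ and send $a_{w\setminus t}$ to a Morley sequence over $M^\delta$ lying inside $M$. Such a sequence exists because $M$ is saturated. The map $f$ is elementary, because $(a_{w\setminus t},a_t)$ and $(f(a_{w\setminus t}),a_t)$ are both Morley sequences over $M^\delta$.

By recursion on $u\in\mathcal T'$ we define elementary maps

$$f_u:D_u^\delta\to D_{u\cap t}$$

extending $f|M^\delta a_u$ and all $f_v$ with $v\subsetneq u$. For $u\subsetneq t$, take the identity. For any other $u$, apply the induction hypothesis to the family of proper subsets of $u$. It shows that $f|a_u$ and the $f_v$, $v\subsetneq u$, form an elementary map on $\partial_u^\delta$. This map has range in $D_{u\cap t}$. Extend it to $D_u^\delta$ by saturation of $D_{u\cap t}$.

By the induction hypothesis for $\mathcal T'$, one automorphism extends $f$ and all the $f_u$. It fixes $\partial_t^\delta$. It maps $R$ into $\partial_t$, because maximality of $t$ gives $u\cap t\subsetneq t$ for every $u\in\mathcal T'$. ∎

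**Lemma 5 (Extension).** *Let $\delta<\gamma$ be good. Let $g$ be an elementary map on $M^\gamma a_w$ that fixes $M^\delta a_w$. Let $(E_u)_{u\in\mathcal T}$ be $\lambda$-saturated models, increasing in $u$, with $D_u^\delta\subseteq E_u$ and $g(M^\gamma)\subseteq E_\emptyset$. Then $g$ extends to an automorphism that fixes each $D_u^\delta$ and maps each $D_u^\gamma$ into $E_u$.*

*In particular, $D_u^\delta\perp_{M^\delta a_w}M^\gamma$ for all $u\in\mathcal T$.*

*Proof.* We define compatible elementary maps $g_u:D_u^\gamma\to E_u$ fixing $D_u^\delta$, starting with $g_\emptyset=g|M^\gamma$.

Given $g_v$ for all $v\subsetneq u$, Lemma 4 at $\gamma$ gives an automorphism $\sigma$ extending them and $g$. It fixes $\partial_u^\delta$. Since $D_u^\delta\perp_{\partial_u^\delta}\partial_u^\gamma$, the map $(\sigma|\partial_u^\gamma)\cup\mathrm{id}_{D_u^\delta}$ is elementary. Its range lies in $E_u$, so it extends to $g_u$ by saturation. Once all the $g_u$ are defined, apply Lemma 4 again.

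For the last assertion, let $g$ be arbitrary and let all the $E_u$ be one large enough model. ∎

**Proposition 6.** *There is a model $N$ containing $M$ and all the $a_j$ with the following property. For every $c\in N$ there are a finite $w\subseteq J$ and $\delta<\lambda$ such that $c\perp_{M^\delta a_w}M^{\delta+1}$.*

*Proof.* It suffices to build a system on all finite subsets of $J$. The directed union $N=\bigcup_w D_w$ is then as required. Indeed, each $c\in N$ lies in some $D_w^\delta$ with $\delta$ good for $\mathcal P(w)$, and the last assertion of Lemma 5 applies.

We construct $D_w$ by recursion on $|w|$. Let $|w|=n>0$, and suppose the system is given on the family $\mathcal T$ of proper subsets of $w$. We verify the hypotheses of Proposition 3 for $A=\partial_w$. Let $\delta$ be a good limit ordinal for which Lemma 1(c) holds.

*Hypothesis (ii).* Let $f$ be a map on $\partial_w^\delta$ that is elementary on each $\partial_w^i$, $i<\delta$. On each $D_u^\delta$ it is the union of a chain of $K$-embeddings, so it is elementary there. After composing with an automorphism, we may assume that $f$ fixes $M^\delta$. Then $f(a_w)\equiv_{M^i}a_w$ for all $i<\delta$. By Lemma 1(c), $f$ is elementary on $M^\delta a_w$. By Lemma 4, $f$ is elementary.

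*Hypothesis (i).* It suffices to treat $Y=\partial_w^\gamma$ for good $\gamma>\delta$. Take a model $P\supseteq\partial_w^\delta$ and work in $F(P)$, with $F$ chosen so that the models $E_u=F(D_u^\delta)$ are $\lambda$-saturated. Choose an elementary map $g:M^\gamma\to F(M^\delta)$ fixing $M^\delta$.

By $(*)$, the type of $g(M^\gamma)$ over $M^\delta a_w$ has a global $M^\delta$-invariant extension. Symmetry therefore gives $a_w\models q^{(n)}|g(M^\gamma)$. We also have $a_w\models q^{(n)}|M^\gamma$, and $q^{(n)}$ is $M^\delta$-invariant. Hence $g\cup\mathrm{id}_{a_w}$ is elementary.

By Lemma 5, this map extends to an automorphism that fixes $\partial_w^\delta$ and sends $\partial_w^\gamma$ into

$$a_w\cup\bigcup_{u\in\mathcal T}F(D_u^\delta)\subseteq F(\partial_w^\delta).$$

Now $(*)$ gives a global $\partial_w^\delta$-invariant extension of $\mathrm{tp}(\partial_w^\gamma/\partial_w^\delta)$.

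Proposition 3 now provides $D_w$. ∎

## 6. Proof of Theorem C

Suppose that $L$ is $\lambda$-saturated but not saturated. Then $L$ omits a $1$-type $p$ over some $L_0\le L$ of size $\chi$, where $\lambda\le\chi<|L|$.

**Step 1.** *There is a nonalgebraic global $L$-invariant $1$-type $q$ such that $q|Z$ is realized in $L$ for every $Z\subseteq L$ of size $\le\chi$.*

Otherwise choose a counterexample $Z_q$ for each nonalgebraic $L$-invariant $q$. Build a continuous chain $(P_i)_{i\le\lambda}$ of submodels of $L$ of size $\chi$, such that $P_{i+1}\supseteq Z_q$ for every nonalgebraic $P_i$-invariant $q$. This is possible because there are at most $\chi$ such $q$, by Lemmas 1(a) and 2(b).

Take $b\in L\setminus P_\lambda$. By Lemma 2(b), $\mathrm{tp}(b/P_\lambda)$ has a nonalgebraic global extension $q$ that is invariant over some $P_i$ with $i<\lambda$. Then $b$ realizes $q|Z_q$, a contradiction.

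Fix such a $q$. By Lemma 2(b) it is invariant over a small $M^0\le L$. By (H2), choose an infinite cardinal $J$ such that all models of size $\ge J$ are $\lambda^+$-saturated. Let $(a_j)_{j\in J}$ be a Morley sequence in $q$ over $L$. Its members are distinct.

**Step 2.** *Let $M^0\le M'\le L$ with $M'$ small, let $w\subseteq J$ be finite, and let $c\in\mathfrak C$. Then there are a small $Z\subseteq L_0$ and $c'\equiv_{M'a_w}c$ with $c'\not\models p|Z$.*

By Step 1, $L$ contains a Morley sequence of length $|w|$ over $L_0M'$. So some automorphism $\sigma$ fixing $L_0M'$ sends $a_w$ into $L$. By $\lambda$-saturation, some $d\in L$ has the same type as $\sigma(c)$ over $M'\sigma(a_w)$. Since $L$ omits $p$, Lemma 2(c) gives a small $Z\subseteq L_0$ with $d\not\models p|Z$. Take $c'=\sigma^{-1}(d)$.

**Step 3.** For a given $M'$, fewer than $\lambda$ sets $Z$ suffice in Step 2 for all $w$ and $c$. This is because tuples $a_w$ of the same length are conjugate over $L$, and there are fewer than $\lambda$ $1$-types over $M'a_w$.

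We can therefore build a continuous chain $(M^i)_{i<\lambda}$ of small submodels of $L$ such that $M^{i+1}$ contains these sets $Z$ for $M'=M^i$ and realizes all $1$-types over $M^i$. Its union $M$ is saturated of size $\lambda$. Let $N$ be the model given by Proposition 6.

Let $c\in N$, and take $w$ and $\delta$ with $c\perp_{M^\delta a_w}M^{\delta+1}$. By construction there are $Z\subseteq L_0\cap M^{\delta+1}$ and $c'\equiv_{M^\delta a_w}c$ with $c'\not\models p|Z$. Weak orthogonality gives $c\equiv_Z c'$, so $c\not\models p|Z$.

Thus $N$ omits $p|(L_0\cap M)$, a type over a subset of $N$ of size at most $\lambda$. But $|N|\ge J$, so $N$ is $\lambda^+$-saturated. This contradiction proves Theorem C. ∎

## 7. The large cardinal theorems

### Proof of Theorem A

Put $\theta=\mathrm{LS}(K)$ and $\lambda=\theta^+$. We check the hypotheses of Theorem C by known arguments (compare [MS, Bo]). A nonprincipal $\kappa$-complete ultrafilter on $\kappa$ gives (H1) and shows that there are no maximal models.

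*Amalgamation.* First let $\kappa$ be uncountable, and let $M_0\le M_1,M_2$. For each $X\in[M_1\cup M_2]^{<\kappa}$, choose $M_{l,X}\le M_l$ of size $\theta$ containing $X\cap M_l$, with $M_{0,X}\le M_{1,X},M_{2,X}$. Amalgamate these by Fact I, and take the ultraproduct by a fine $\kappa$-complete ultrafilter $V$. The diagonal copy of $M_l$ lies in $\prod_X M_{l,X}/V\le M_l^V$. By coherence it is a $K$-submodel of $\prod_X M_{l,X}/V$. So we obtain an amalgam of the original models.

For $\kappa=\aleph_0$, Lindström's argument replaces Fact I. We show by induction that $K$-embeddings preserve all first-order formulas. Suppose they preserve $\varphi$ and $\neg\varphi$. A chain construction gives a model of size $\mu$ that satisfies every instance $\exists x\,\varphi(x,e)$ over it that holds in some $K$-extension. If any model $M$ lacked this property, so would a model of size $\mu$ between $M$ and a large ultrapower of $M$. This contradicts categoricity, so the induction goes through. Conversely, by the Keisler–Shelah theorem and coherence, first-order elementary embeddings between members of $K$ are $K$-embeddings. We can thus amalgamate by embedding $M_1$ over $M_0$ into a suitable $M_0^V\le M_2^V$.

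*Joint embedding.* Every model has an extension of size $\ge\mu$, which contains a copy of the model of size $\mu$. Amalgamate over that model.

*(H3).* More generally, let $f$ be a map on a set $A$ that is elementary on every $X\in[A]^{<\kappa}$. Choose models $N'\ge N\supseteq A$ and $K$-embeddings $f_X:N\to N'$ extending $f|X$. Their ultraproduct by a fine $\kappa$-complete ultrafilter $V$ restricts to a $K$-embedding $N\to(N')^V$ extending $f$. Embedding $(N')^V$ into $\mathfrak C$ over $N'$ shows that $f$ is elementary. In particular, distinct $1$-types differ on a set of size $<\kappa$.

*(H2).* Let $\rho\ge\theta$. Suppose that a model $N$ of size $\ge h(\rho)$ omits a type $p$ over some $M\le N$ of size $\rho$. Expand $N$ by the $\theta$ functions of the presentation theorem. Enlarging $M$ and extending $p$, we may assume that $M$ is closed under these functions.

Apply Morley's method with constants for $M$. It gives an expanded model generated by $M$ and a sequence $I$ of length $\mu$ that is indiscernible over $M$. In this model, the hull of $M$ and any finite part of $I$ embeds into $N$ over $M$.

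Hence, for each term $t$ with parameters in $M$, the values of $t$ on increasing tuples from $I$ all have one type over $M$, and this type is not $p$. It differs from $p$ on a set $Z_t\subseteq M$ of size $<\kappa$. Closing off in $\omega$ steps, we find a substructure $M'\subseteq M$ of size $\theta$ that contains $Z_t$ for every term $t$ with parameters in $M'$. The hull of $M'\cup I$ is then a model of size $\mu$ omitting $p|M'$, contrary to Fact II. So all models of size $\ge h(\rho)$ are $\rho^+$-saturated.

*Conclusion.* By Theorem C, every $\theta^+$-saturated model is saturated. By Fact II, the model of size $\mu$ is $\theta^+$-saturated, and hence so is every larger model. By Morley's omitting types theorem, there is $\chi<h(\theta)$ such that every model of size $\ge\chi$ is $\theta^+$-saturated. So all models of size $\ge\min(\mu,\chi)$ are saturated. Models exist in each such cardinal, and saturated models of the same size are isomorphic. ∎

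### Proof of Corollary B

For (1), the class $K_{\ge\kappa}$ has Löwenheim–Skolem number $\kappa$ and is $\kappa$-compact. This is Łoś's theorem for AECs [Bo, Theorem 4.3], which says that an AEC with $\mathrm{LS}(K)<\kappa$ is closed under $\kappa$-complete ultraproducts.

For (2), put $\theta=|T|+|\tau|+\kappa$. Take the models of $T$ of size $\ge\theta$, ordered by elementarity for the fragment generated by $T$. This AEC has Löwenheim–Skolem number $\theta$, and it is $\kappa$-compact by Łoś's theorem for $L_{\kappa,\omega}$.

In both cases apply Theorem A. ∎

### Proof of Theorem D

Choose measurable cardinals $\kappa$ and $\lambda$ with $\theta_0<\kappa<\lambda$. Suppose that $\mathrm{LS}(K)\le\theta_0$ and that $K$ is categorical in unboundedly many cardinals. We apply Theorem C to $K_{\ge\kappa}$.

This class is closed under $\kappa$-complete ultraproducts, so it satisfies (H1) and has no maximal models. Fact I, applied in arbitrarily large cardinals, gives amalgamation, and joint embedding follows as before. Fact II, applied in arbitrarily large cardinals, gives (H2). For (H3), repeat the ultraproduct argument above, using the members $A^i$ of a filtration in place of the sets $X$ and a nonprincipal $\lambda$-complete ultrafilter on $\lambda$.

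By Theorem C and (H2), all sufficiently large models are saturated. So $K$ is categorical on a tail of cardinals.

Thus the categoricity spectrum of an AEC with $\mathrm{LS}(K)\le\theta_0$ is either bounded or contains a tail. Up to renaming the vocabulary there is only a set of such AECs, since each is determined by its models of size $\le\theta_0$ and their ordering. Take $\mu_0$ above all the bounded spectra and above the starting points of all the tails. ∎
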